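\documentclass{amsart}
\usepackage{amsthm,amsmath,amssymb,hyperref}
\usepackage[margin=1.15in]{geometry}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}

\newcommand{\X}{\mathfrak{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lo}{\tilde{o}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\RelFix}{\mathrm{RelFix}}
\newcommand{\Dep}{\mathrm{Dep}}
\newcommand{\lk}{\mathrm{lk}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{con}[thm]{Construction}
\newtheorem{question}[thm]{Question}

\subjclass[2020]{05E30, 05E18, 20B25}
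\keywords{Coherent configuration, primitive, automorphism group, fixity, product action}

\begin{document}

\title{Primitive coherent configurations with many automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a primitive coherent configuration on $n$ vertices either is a Cameron sandwich or has at most $\exp((\log n)^{O(1)})$ automorphisms. This proves a conjecture of Babai, in the corrected form proposed by Eberhard, and it implies the transitivity conjecture of Pyber. No assumption is made on the rank.
\end{abstract}

\maketitle

\section{Introduction}

In this paper, a \emph{coherent configuration} $\X$ is a set $V$ of $n\ge2$ \emph{vertices}, together with a colouring $c$ of $V\times V$ that has three properties: the diagonal is a colour class; $c(x,y)$ determines $c(y,x)$; and, for all colours $i,j$, the number of $w\in V$ with $c(x,w)=i$ and $c(w,y)=j$ depends only on $c(x,y)$. It is \emph{primitive} if each nondiagonal colour class is a connected digraph. We write $\Aut(\X)$ for the group of colour-preserving permutations of $V$. The \emph{relative fixity} $\RelFix(\X)$ is the largest proportion of vertices fixed by a nontrivial automorphism (and $0$ if there is none). Logarithms are to base $2$.

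The orbitals of a primitive permutation group form a primitive coherent configuration, and such configurations are called \emph{schurian}. For these, the classification of finite simple groups shows that very large symmetry has a single source, the product action of symmetric groups on tuples of subsets. Cameron~\cite{Cameron} proved this for groups of large order, and Liebeck and Saxl~\cite{LS} for groups of large fixity. Building on~\cite{BG}, Barbieri and Poto\v{c}nik~\cite{BP} studied the vertex-primitive digraphs of relative fixity above $\frac13$, and described them as merged product action digraphs.

Babai conjectured that this phenomenon is caused by regularity alone, so that it should persist when no primitive group is present (see~\cite[Conjecture~12.1]{BabaiICM}). In 1981 he proved that a primitive coherent configuration with more than two colours has at most $\exp(O(n^{1/2}\log^2n))$ automorphisms~\cite{Babai81}. Sun and Wilmes~\cite{SW} lowered the bound to $\exp(O(n^{1/3}\log^{7/3}n))$, with two further families of exceptions. For strongly regular graphs, Chen, Sun and Teng~\cite{CST} replaced the exponent $1/3$ by $9/37$. Bounds on the fixity have been obtained for strongly regular graphs~\cite{Babai14}, for configurations with four colours~\cite{Kivva4}, and for distance-regular graphs~\cite{Kivva,PS}. The central problem of this line of work is the following.

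\begin{question}
Which primitive coherent configurations have more than quasipolynomially many automorphisms?
\end{question}

Babai expected only the orbital configurations of Cameron's groups. Eberhard~\cite{Eberhard} found nonschurian examples, and proposed the \emph{sandwich conjecture}: every example arises from the next construction. We prove that conjecture here.

\begin{con}\label{con:sandwich}
Let $m,k,d$ be positive integers with $m\ge2k$, and let $P_1,\ldots,P_d$ be disjoint sets of size $m$. Let $V$ consist of the subsets of $P_1\cup\dots\cup P_d$ that meet each $P_t$ in $k$ elements. The \emph{profile} of a pair $(x,y)\in V\times V$ is the vector
\[\bigl(|x\cap y\cap P_1|,\ldots,|x\cap y\cap P_d|\bigr)\,.\]
A coherent configuration on $V$, or an isomorphic copy of it, is a \emph{Cameron sandwich} if the profile of a pair determines its colour, and the colour determines the profile up to the order of its entries.
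\end{con}

\begin{remark}\label{rem:sandwich}
For $d=1$ we obtain the Johnson schemes. For $k=1$, the coarsest Cameron sandwich is the Hamming scheme. Every Cameron sandwich admits $\Sym(m)^d$ as a transitive group of automorphisms. Every union of its colour classes is a union of direct products of distance-$i$ Johnson graphs, and so it is a merged product action digraph in the sense of~\cite{BP}.
\end{remark}

Our main result is the following.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ with the following property. If $\X$ is a primitive coherent configuration on $n$ vertices and $\X$ is not a Cameron sandwich, then
\[|\Aut(\X)|\le 2^{(\log n)^C}\qquad\text{and}\qquad \RelFix(\X)\le 1-(\log n)^{-C}\,.\]
\end{thm}

The bound on the order is the sandwich conjecture, while the bound on the fixity is a by-product of the proof. Part $(a)$ of the next corollary is Pyber's transitivity conjecture, as recorded in~\cite{Eberhard}.

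\begin{cor}\label{cor:main}
Let $\X$ be a primitive coherent configuration on $n$ vertices.
\begin{enumerate}[$(a)$]
\item If $\Aut(\X)$ is intransitive, then $|\Aut(\X)|\le2^{(\log n)^C}$.
\item If $\X$ is not schurian, then $|\Aut(\X)|\le\exp(O(n^{1/8}\log n))$, and the exponent $1/8$ is best possible.
\item If a digraph $\Gamma$ is a union of colour classes of $\X$, then either $\Gamma$ is a merged product action digraph built from distance-$i$ Johnson graphs, or $|\Aut(\Gamma)|\le2^{(\log n)^C}$.
\end{enumerate}
\end{cor}

We deduce Theorem~\ref{thm:main} from a statement about abelian groups whose orbits hardly change when a few vertices are fixed.

\begin{de}\label{de:stable}
Let $M$ be a positive integer. A nontrivial abelian group $H\le\Aut(\X)$ is \emph{$M$-stable} if, for every set $Z$ of at most $M$ vertices, at most $n/M$ vertices $x$ satisfy $x^{H_{(Z)}}\ne x^H$. Here $H_{(Z)}$ is the pointwise stabilizer of $Z$.
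\end{de}

\begin{thm}\label{thm:stable}
There is an absolute constant $C_0$ such that every primitive coherent configuration on $n$ vertices that admits an $M$-stable group, for some $M\ge(\log n)^{C_0}$, is a Cameron sandwich.
\end{thm}

\begin{remark}
Theorem~\ref{thm:stable} does not use the classification of finite simple groups. The classification enters Theorem~\ref{thm:main} only through Pyber's theorem on large abelian subgroups~\cite{Pyber}. We do not compute $C$, and we do not claim that individualizing few vertices and refining the colours splits $\X$ completely.
\end{remark}

The main new step is in Section~\ref{sec:closest}. Suppose that $y$ and $z$ are two vertices that are as similar as possible. Since $H$ is abelian, every vertex of $y^{H_z}$ is equally similar to every vertex of $z^{H_y}$. An inequality between the centroids of these two orbits then shows that, once $z$ is fixed, fixing one suitable vertex far from $z$ also fixes $y$. Dependencies of this kind multiply as more vertices are fixed, and this contradicts stability unless the vertices behave like subsets of a set.

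Several ingredients come from elsewhere. Section~\ref{sec:expansion} uses the entropy estimate for random walks of~\cite{BDKY}, averaging over geodesics as in~\cite{BS,PS}, and the distinguishing numbers of~\cite{Babai81}. Section~\ref{sec:cliques} is a variant of the clique arguments of~\cite{Metsch,SW}. Fixing vertices until a potential stops changing is modelled on correlation rounding~\cite{BRS}, and Proposition~\ref{prop:growth} was suggested by the lower bound for two-query locally decodable codes~\cite{GKST}.

Theorem~\ref{thm:stable} is proved in Sections~\ref{sec:expansion}--\ref{sec:recognition}. Theorem~\ref{thm:main} and Corollary~\ref{cor:main} are deduced in Section~\ref{sec:main}.

\section{Basic concepts and notations}

\subsection{Coherence}
We write $n_i$ for the valency of a colour $i$, and $i^*$ for its reverse. The real $V\times V$ matrices whose entries depend only on the colour form an algebra $\cA$, which is closed under transposition. The words \emph{by coherence} refer to the following fact: a sum over $w\in V$ of a function of $c(x,w)$, $c(w,y)$ and $c(x,y)$ depends only on $c(x,y)$. Connected colour classes are strongly connected, because their in- and out-valencies agree. Random choices are uniform unless we say otherwise.

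\subsection{Abelian groups}
Let $H\le\Aut(\X)$ be abelian, and write its character group $\widehat H$ additively. If $x$ is a vertex, or any other object on which $H$ acts, let $C_x\le\widehat H$ be the group of characters that are trivial on $H_x$. Put $C_Z=\sum_{z\in Z}C_z$. By duality,
\begin{equation}\label{eq:orbit}
|x^H|=|C_x|\qquad\text{and}\qquad |x^{H_{(Z)}}|=|C_x:C_x\cap C_Z|\,.
\end{equation}
Thus $M$-stability says that, if $|Z|\le M$, then at most $n/M$ vertices $x$ satisfy $C_x\cap C_Z\neq0$.

Two vertices $x,y$ are \emph{independent} if $C_x\cap C_y=0$, and \emph{dependent} otherwise. The set $\Dep(y)$ of vertices dependent on $y$ is $H$-invariant. The annihilator of $C_x\cap C_y$ is $H_xH_y$, and therefore
\begin{equation}\label{eq:indep}
c(x,y^h)=c(x,y)\qquad\text{whenever every character in $C_x\cap C_y$ is trivial on $h$.}
\end{equation}
For independent $x$ and $y$, this applies to all $h\in H$.

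\subsection{Asymptotic conventions}
We prove Theorem~\ref{thm:stable} by contradiction. Put $L=\log n$. If the theorem fails, then for each positive integer $\nu$ there is a primitive coherent configuration $\X$ that is not a Cameron sandwich and admits an $M$-stable group $H$ with $M\ge L^\nu$. Here $n\ge3$. Taking for $Z$ a single vertex moved by $H$ gives $n\ge M$, so $n\to\infty$. \emph{We work with this sequence until the end of Section~\ref{sec:recognition}.} We suppress the index $\nu$ and assume that it is large.

For nonnegative quantities $a,b$, we write
\begin{itemize}
\item $a\lesssim b$ if, for \emph{some} constant $A$, we have $a\le L^Ab$ for all large $\nu$;
\item $a\ll b$ if, for \emph{every} constant $A$, we have $a\le L^{-A}b$ for all large $\nu$.
\end{itemize}
The symbol $\lo(b)$ denotes a term of absolute value $\ll b$, and $a\approx b$ means $a=b+\lo(b)$. A quantity is \emph{negligible} if it is $\lo(1)$, and \emph{almost all} means all but a negligible proportion. All estimates are uniform in the vertices, colours and other objects that occur in them.

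If $a\ll b$ fails, then $a\gtrsim b$ on a subsequence. If $a\gtrsim b$ fails, then $a\ll b$ on a subsequence. We pass to subsequences freely. A sum of $\lesssim1$ negligible terms is negligible, and so is the square root of a negligible quantity. Hence, by Markov's inequality, a nonnegative random variable with negligible mean is almost always negligible.

Let $U$ be the set of vertices moved by $H$, and put $u=|U|/n>0$. We allow $u$ to be negligible, so many error terms will be measured against $u$. Note that $1/M\ll1$ and $|\Dep(y)|\le n/M$, and that $\Dep(y)$ is empty for $y\notin U$. So, for two random vertices,
\begin{equation}\label{eq:dep}
\Pr[x\text{ and }y\text{ are dependent}]\le u/M\,.
\end{equation}

\section{Expansion}\label{sec:expansion}

For a nondiagonal colour $i$, let $W_i$ be its adjacency matrix divided by $n_i$, and put $S_i=\frac12(W_i+W_{i^*})$. Let $1-\gamma_i$ be the second largest eigenvalue of $S_i$, and put $\gamma=\min_i\gamma_i$. By primitivity, $\gamma>0$.

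\begin{prop}\label{prop:gap}
We have $\gamma\gtrsim1$.
\end{prop}
\begin{proof}
Suppose that $\gamma=\gamma_j\ll1$. Adjacency and distance refer to the graph formed by the colours $j$ and $j^*$. Put $W=\frac12(I+S_j)$ and $\lambda=1-\gamma/2$.

\emph{Step 1: a spherical embedding.} Let $E\in\cA$ be the orthogonal projection onto the $(1-\gamma)$-eigenspace of $S_j$, and let $e_x$ be the column of $E$ indexed by $x$, scaled to length $1$. If $x\ne y$ and $c(x,y)=i$, then $\langle e_x,e_y\rangle=\operatorname{tr}(S_iE)/\operatorname{tr}E\le1-\gamma$. Hence
\begin{equation}\label{eq:sep}
\|e_x-e_y\|^2\ge2\gamma\qquad(x\ne y)\,.
\end{equation}
Decompose $e_x=\sum_\chi e_x^\chi$ into isotypic components for the action of $H$ on $\mathbb{C}^V$. Since $H_x$ fixes $e_x$, only characters in $C_x$ occur. Let $g_x$ be the vector indexed by $\widehat H\setminus\{0\}$ with entries $\|e_x^\chi\|$. Then $\|g_x\|\le1$, and $\|\E_xg_x\|^2=\E_{x,y}\langle g_x,g_y\rangle\le u/M$ by~\eqref{eq:dep}.

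\emph{Step 2: smoothing.} All rows of $W^t$ have the same entropy $h_t\in[0,\ln n]$. Choose an integer $0\le t\le1/\gamma$ with $h_{t+1}-h_t\le\gamma L$. Relative entropy dominates the squared Hellinger distance, so
\[h_{t+1}-h_t=\sum_yW(z,y)\,\mathrm{KL}\bigl(W^t(y,\cdot)\,\big\|\,W^{t+1}(z,\cdot)\bigr)\ge\sum_yW(z,y)\Bigl\|\sqrt{W^t(y,\cdot)}-\sqrt{W^{t+1}(z,\cdot)}\Bigr\|^2.\]
By coherence, the last norm depends only on $c(z,y)$. The term $y=z$ has weight $\frac12$, and each of the colours $j,j^*$ has total weight at least $\frac14$. Thus, for adjacent $y$ and $z$,
\begin{equation}\label{eq:hell}
\Bigl\|\sqrt{W^t(y,\cdot)}-\sqrt{W^t(z,\cdot)}\Bigr\|\le4\sqrt{\gamma L}\,.
\end{equation}
Put $G_z=\sum_xW^t(z,x)g_x$. By~\eqref{eq:hell} and the Cauchy--Schwarz inequality, $\|G_y-G_z\|\le8\sqrt{\gamma L}$ for adjacent $y,z$.

The nontrivial eigenvalues of $W$ lie in $[0,\lambda]$, so $\E_z\|G_z\|^2\le\lambda^{2t}\E_z\|g_z\|^2+u/M$. On the other hand, $\sum_xW^t(z,x)e_x=\lambda^te_z$, so $G_z\ge\lambda^tg_z$ in each coordinate. Since $g_z$ is supported on $C_z$, we obtain
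\begin{equation}\label{eq:tight}
\E_z\sum_{\chi\notin C_z}G_z(\chi)^2\le u/M\,.
\end{equation}

\emph{Step 3: stabilizers fix large balls.} Put $r=\lfloor\gamma^{-1/2}L^{-3}\rfloor$. Call a vertex $v$ \emph{bad} if some $y$ within distance $r$ of $v$ satisfies $C_y\not\le C_v$. Given a bad $v$, choose $y$ as close to $v$ as possible, and let $z$ be a neighbour of $y$ that is closer to $v$. Then $C_z\le C_v$. Write $\|\cdot\|_v$ for the norm taken over the coordinates outside $C_v$. Applying~\eqref{eq:sep} to $y$ and $y^h$, where $h\in H_v\setminus H_y$, gives $\|g_y\|_v\ge\sqrt{\gamma/2}$.

For $\chi\notin C_v$ we have $e_z^\chi=0$, and so
\[\lambda^te_y^\chi=\sum_x\bigl(W^t(y,x)-W^t(z,x)\bigr)e_x^\chi\,.\]
For $a,b\ge0$ and $0<\xi\le1$, we have $|a-b|\le\xi b+2\xi^{-1}(\sqrt a-\sqrt b)^2$. Together with~\eqref{eq:hell} and $\lambda^t\ge\frac12$, this yields
\[\tfrac12\sqrt{\gamma/2}\le\xi\|G_z\|_v+32\gamma L/\xi\,.\]
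Taking $\xi=L^2\sqrt\gamma$, we find $\|G_z\|_v\ge1/(3L^2)$. Therefore $\|G_v\|_v\ge\|G_z\|_v-8r\sqrt{\gamma L}\ge1/(4L^2)$. By~\eqref{eq:tight}, the proportion of bad vertices is at most $16L^4u/M\ll u$.

\emph{Step 4: conclusion.} The diameter is $O(L/\sqrt\gamma)$. Indeed, a rescaled Chebyshev polynomial of this degree equals $1$ at $1$ and has modulus less than $1/n$ on $[-1,1-\gamma]$, so its value at $S_j$ has only positive entries.

Choose random vertices $x,x'$ and a random geodesic $x=x_0,x_1,\ldots$ from $x$ to $x'$, which stays at $x'$ after reaching it. The probability that $x_i=w$ is a sum over $x,x'$ of a function of the colours of the triangle $x,w,x'$. By coherence, each $x_i$ is uniformly distributed. The sequence $x_0,x_r,x_{2r},\ldots$ reaches $x'$ in $O(L^4)$ steps. So, outside an event of probability $\ll u$, none of its terms is bad, and then $C_{x'}\le C_x$. Hence $x$ and $x'$ are dependent with probability at least $u-\lo(u)$, contrary to~\eqref{eq:dep}.
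\end{proof}

\begin{cor}\label{cor:exp}
Let $\Gamma$ be a nonempty union of nondiagonal colour classes.
\begin{enumerate}[$(a)$]
\item If $0<|B|\le n/2$, then a proportion $\gtrsim1$ of the arcs of $\Gamma$ that start in $B$ end outside $B$.
\item If $\Gamma$ is symmetric, then for some $t\lesssim1$ all $t$-step transition probabilities of the lazy random walk on $\Gamma$ lie in $[\frac1{2n},\frac2n]$. In particular, $\Gamma$ has diameter $\lesssim1$.
\end{enumerate}
Moreover, some colour has valency $\approx n$.
\end{cor}
\begin{proof}
Parts $(a)$ and $(b)$ are the usual consequences of a spectral gap. For the last claim, consider the number of $w$ with $c(w,x)\ne c(w,x')$. This is a metric on $V$ that depends only on $c(x,x')$. By~\eqref{eq:indep}, it is at most $n/M$ on a pair $(y,y^h)$ with $y^h\ne y$. By $(b)$, it is then $\ll n$ on all pairs. Averaging over $x$ and $x'$ gives $\sum_i(n_i/n)^2\approx1$.
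\end{proof}

The colour of valency $\approx n$ is symmetric. We call two vertices \emph{remote} if their pair has this colour. Let $N(y)$ be the set of vertices that are not remote from $y$, including $y$ itself, and put
\[K=|N(y)|\,,\qquad\rho=K/n\ll1\,,\qquad\lambda(x,y)=|N(x)\cap N(y)|\,.\]
Let $\mu$ be the value of $\lambda$ on remote pairs. Since $\sum_x\lambda(x,y)=K^2$, we have $\mu\le2\rho K$. In the same way, let $x,z$ be remote, and let $y$ be a random vertex with $c(z,y)$ equal to a prescribed colour. The probability that $y\in N(x)$ does not depend on the choice of $x$ remote from $z$, and so
\begin{equation}\label{eq:rho}
\Pr[y\in N(x)]\le K/(n-K)\le2\rho\,.
\end{equation}

\section{Cliques}\label{sec:cliques}

A \emph{clique} is a set of vertices no two of which are remote. If $Q$ is a maximal clique and $z\notin Q$, then $z$ is remote from some vertex of $Q$, and therefore
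\begin{equation}\label{eq:clique}
|Q\cap N(z)|\le\mu\,.
\end{equation}
In particular, distinct maximal cliques share at most $\mu$ vertices.

Put $\theta=(2\rho)^{1/4}\ll1$, so that $\mu\le\theta^4K$. Let $\cQ_\sigma(y)$ be the set of maximal cliques of size at least $\sigma$ that contain $y$. If $\sigma\ge\theta K$, then $|\cQ_\sigma(y)|\le2K/\sigma$. Indeed, by inclusion--exclusion, $\lfloor2K/\sigma\rfloor+1$ such cliques would cover more than $K$ vertices.

\begin{lem}\label{lem:cliques}
For each vertex $y$, all but $O(\theta K)$ vertices $x\in N(y)$ have both of the following properties.
\begin{enumerate}[$(a)$]
\item If $\lambda(x,y)\ge2\theta K$, then $x$ lies in a member of $\cQ_{\theta K}(y)$.
\item If $x\in Q\in\cQ_{\theta K}(y)$, then $|Q|\le\lambda(x,y)\le|Q|+\theta^2K$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $Y_x=N(x)\cap N(y)$. Each remote pair lies in at most $\mu$ of these sets. So, for all but $2\theta^2K$ vertices $x$, the set $Y_x$ contains at most $\theta^2K^2/2$ ordered remote pairs. Take such an $x\in N(y)$ with $|Y_x|\ge2\theta K$. Delete from $Y_x$ the vertices that are remote from more than $|Y_x|/4$ of its elements. At most $\theta K$ vertices are deleted, and $x,y$ are not among them. Any two remaining vertices $v,v'$ have $\lambda(v,v')\ge|Y_x|/2>\mu$, so the remaining vertices form a clique. This proves $(a)$.

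For $Q\in\cQ_{\theta K}(y)$, inequality~\eqref{eq:clique} gives $\sum_{x\in Q}(\lambda(x,y)-|Q|)\le K\mu$, and all terms are nonnegative. So at most $\theta^2K$ vertices of $Q$ violate $(b)$. There are at most $2/\theta$ cliques $Q$.
\end{proof}

Call $\sigma\ge2\theta K$ a \emph{threshold} if at most $2\theta K$ vertices $x\in N(y)$ satisfy $\sigma\le\lambda(x,y)<\sigma+\theta^2K$. This does not depend on $y$. Every interval of length $\theta K$ in $[2\theta K,\infty)$ contains a threshold. For a threshold $\sigma$, put
\[R_\sigma^+(y)=\{x\in N(y):\lambda(x,y)\ge\sigma\}\,,\qquad R_\sigma^-(y)=N(y)\setminus R_\sigma^+(y)\,.\]
By Lemma~\ref{lem:cliques},
\begin{equation}\label{eq:union}
R_\sigma^+(y)\text{ consists of }\textstyle\bigcup\cQ_\sigma(y)\text{ and }\ll K\text{ further vertices.}
\end{equation}

\begin{de}
A symmetric union $R$ of nonremote colour classes is \emph{admissible} if $|R(y)|\gtrsim K$ and $|(R(y)\cap N(z))\setminus R(z)|\ll K$ for all vertices $y,z$.
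\end{de}

\begin{lem}\label{lem:adm}
Let $\sigma$ be a threshold and let $R\in\{R_\sigma^+,R_\sigma^-\}$. If $|R(y)|\gtrsim K$, then $R$ is admissible.
\end{lem}
\begin{proof}
In both cases we must show that $|R_\sigma^+(y)\cap R_\sigma^-(z)|\ll K$ for all $y,z$. A clique in $\cQ_\sigma(y)$ misses $R_\sigma^-(z)$ if it contains $z$, and otherwise meets it in at most $\mu$ vertices. Now apply~\eqref{eq:union}.
\end{proof}

\section{Closest pairs}\label{sec:closest}

Fix an admissible relation $R$, with adjacency matrix $A_R$. Let
\[\delta=\min_{y\ne z}|R(y)\setminus R(z)|\,,\]
and let $j$ be a colour that attains this minimum. By Proposition~\ref{prop:gap},
\[n\delta=\operatorname{tr}\bigl(A_R(I-S_j)A_R\bigr)\ge\gamma|R(y)|(n-|R(y)|)\,,\]
so $\delta\gtrsim K$. In this section, an \emph{edge} is an ordered pair of colour $j$ or $j^*$, and $q$ is the valency of the resulting graph. For an edge $e=(y,z)$ and a vertex $x$, put $\bar e=(z,y)$ and
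\[T_e=R(y)\setminus N(z)\,,\qquad T'_e=T_e\setminus\Dep(z)\,,\qquad\alpha(e)=|C_y:C_y\cap C_z|\,,\qquad\beta(x,y)=|C_x\cap C_y|\,.\]
If $x\in T'_e$, then $C_x\cap C_y$ meets $C_z$ trivially, so $\beta(x,y)$ divides $\alpha(e)$. We say that $x$ \emph{decodes} $e$ if $x\in T'_e$ and $\beta(x,y)=\alpha(e)$. In this case
\begin{equation}\label{eq:decode}
C_y=(C_x\cap C_y)\oplus(C_y\cap C_z)\,.
\end{equation}

For a random edge $e$, we have
\begin{equation}\label{eq:alpha}
u\lesssim\Pr[\alpha(e)>1]\le u\,.
\end{equation}
The upper bound is clear. For the lower bound, take a stationary lazy walk $x_0,\ldots,x_t$ with $t$ as in Corollary~\ref{cor:exp}$(b)$. With probability at least $u/2$, the vertex $x_0$ lies in $U$ and is independent of $x_t$. In that case some step satisfies $C_{x_i}\not\le C_{x_{i+1}}$.

By admissibility, $|T_e|\approx\delta$. By~\eqref{eq:dep} and~\eqref{eq:rho},
\begin{equation}\label{eq:TT}
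\E_e|T_e\setminus T'_e|\le2uK/M\,.
\end{equation}
Choose a negligible $\eps\ge(\rho+1/M)^{1/2}$ such that $|T_e|\ge(1-\eps/2)\delta$ for all $e$. Call $e$ \emph{clean} if $T'_e$ and $T'_{\bar e}$ both have size at least $(1-\eps)\delta$. For a clean edge, at most $\eps\delta$ vertices of $R(y)\setminus R(z)$ lie outside $T'_e$. By~\eqref{eq:TT}, the proportion of edges that are not clean is $\ll u$.

\subsection{Decoding}
For a nonempty set $Y$ of vertices, let $\varphi_Y$ be the average of the indicator functions $\one_{R(y)}$ over $y\in Y$.

\begin{lem}\label{lem:centroid}
If every pair in $Y\times Z$ is an edge, then $\|\varphi_Y-\varphi_Z\|^2\le\delta/|Y|+\delta/|Z|$.
\end{lem}
\begin{proof}
Let $d(Y,Z)$ be the average of $\|\one_{R(y)}-\one_{R(z)}\|^2$ over $Y\times Z$. Then
\[\|\varphi_Y-\varphi_Z\|^2=d(Y,Z)-\tfrac12d(Y,Y)-\tfrac12d(Z,Z)\,.\]
Here $d(Y,Z)=2\delta$. By the minimality of $\delta$, we have $d(Y,Y)\ge2\delta(1-1/|Y|)$, and likewise for $Z$.
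\end{proof}

\begin{lem}\label{lem:decode}
Choose an edge $e=(y,z)$ and a vertex $x$ independently at random. Outside an event of probability $\ll u\rho$, the following holds: if $x\in T_e$, then $x\in T'_e$, and either $x$ decodes $e$ or $1<\alpha(\bar e)<\beta(x,y)/2$.
\end{lem}
\begin{proof}
By~\eqref{eq:TT}, we may assume that $e$ is clean and $x\in T'_e$. If $\alpha(e)=1$, then $x$ decodes $e$. So assume that $\alpha(e)>1$, which has probability at most $u$. It suffices to show that, apart from a proportion $\ll u$ of all edges, only $\ll K$ vertices of $T'_e$ violate the conclusion.

Put $Y=y^{H_z}$ and $\varphi=\varphi_Y$, so that $|Y|=\alpha(e)$. By~\eqref{eq:indep},
\begin{equation}\label{eq:phi}
\varphi(x)\ge1/\beta(x,y)\ge1/\alpha(e)\qquad(x\in T'_e)\,.
\end{equation}
Let $\Omega_e$ be the union of the $H_z$-orbits that meet $T'_e$. Its elements are remote from $z$ and independent of $z$. Hence they are remote from all of $z^H$, and $\Omega_e\cap R(y)=T'_e$. On an $H_z$-orbit $O$, the function $\varphi$ equals $|O\cap R(y)|/|O|$. So every $H_z$-invariant function $F$ satisfies
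\begin{equation}\label{eq:sum}
\sum_{x\in\Omega_e}F(x)=\sum_{x\in T'_e}F(x)/\varphi(x)\,.
\end{equation}

\emph{Case 1: $\alpha(\bar e)>1$.} Let $Z=z^{H_y}$. Since $H$ is abelian, every pair in $Y\times Z$ is an image of $e$. The function $\varphi_Z$ vanishes on $\Omega_e$, and $\varphi_Y$ vanishes on $\Omega_{\bar e}$ but not anywhere on $\Omega_e$. Lemma~\ref{lem:centroid}, together with~\eqref{eq:phi} and~\eqref{eq:sum} for $e$ and $\bar e$, gives
\[\sum_{x\in T'_e}\frac1{\beta(x,y)}+\frac{|T'_{\bar e}|}{\alpha(\bar e)}\le\sum_{\Omega_e}\varphi_Y^2+\sum_{\Omega_{\bar e}}\varphi_Z^2\le\frac\delta{\alpha(e)}+\frac\delta{\alpha(\bar e)}\,.\]
As $e$ is clean, it follows that
\[\sum_{x\in T'_e}\Bigl(\frac1{\beta(x,y)}-\frac1{\alpha(e)}\Bigr)\le\eps\delta\Bigl(\frac1{\alpha(e)}+\frac1{\alpha(\bar e)}\Bigr)\,.\]
All terms on the left are nonnegative. If $x$ violates the conclusion, then $\beta(x,y)\le\alpha(e)/2$ and $\beta(x,y)\le2\alpha(\bar e)$, so its term is at least $\frac15(1/\alpha(e)+1/\alpha(\bar e))$. Thus there are at most $5\eps\delta$ such $x$.

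\emph{Case 2: $\alpha(\bar e)=1$.} Now $z^{H_y}=\{z\}$, and we need a larger set $Z$. Fix $y\in U$, and let $\mathcal{Z}$ be the set of all $z$ such that $(y,z)$ is a clean edge and $C_z<C_y$. Partition $\mathcal{Z}$ into classes according to the group $C_z$, and abbreviate $T'_{(y,z)}$ to $T'_z$. We first show that
\begin{equation}\label{eq:star}
|R(y)\setminus(R(y^h)\cup T'_z)|\le2\eps\delta\qquad(z\in\mathcal{Z},\ h\in H_z)\,.
\end{equation}
At most $\eps\delta$ vertices of this set lie outside $R(z)$. Any other vertex $x$ of the set is dependent on $y$, by~\eqref{eq:indep}. So $x^{h^{-1}}$ lies in $R(z)\setminus R(y)$ but not in $T'_{(z,y)}$, which leaves at most $\eps\delta$ possibilities.

Let $z,z'\in\mathcal{Z}$. Suppose that they lie in the same class, and take $h\in H_z\setminus H_y$. Since $|R(y)\setminus R(y^h)|\ge\delta$, inequality~\eqref{eq:star} gives $|T'_z\cap T'_{z'}|\ge(1-4\eps)\delta$.

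Suppose instead that they lie in different classes. By symmetry, we may take $h\in H_{z'}\setminus H_z$. There are at least $\delta$ vertices $x\in R(z)\setminus R(z^h)$, and all of them lie in $\Dep(z)\subseteq\Dep(y)$. Since $(y,z)$ is clean, at most $\eps\delta$ of them lie outside $R(y)$. At most $\eps\delta$ of them lie in $R(y^h)$, because then $x^{h^{-1}}\in R(y)\setminus R(z)$. By~\eqref{eq:star}, at least $(1-4\eps)\delta$ of them lie in $T'_{z'}$, and none lies in $T'_z$. Hence $|T'_z\cap T'_{z'}|\le4\eps\delta$.

Since $\delta\gtrsim K$, it follows that there are $\lesssim1$ classes. Classes of size less than $\eps q$ therefore account for a proportion $\ll u$ of all edges. We may thus assume that the class $Z$ of $z$ has size at least $\eps q$. The group $H_z$ fixes $Z$ pointwise, so Lemma~\ref{lem:centroid} applies to $Y$ and $Z$, and $\psi=\varphi_Z$ is $H_z$-invariant.

The vertices of $\Omega_e\setminus R(y)$ are dependent on $y$. So, for $z'\in Z$, the set $R(z')$ contains at most $\eps\delta$ of them. It also contains at most $4\eps\delta$ vertices of $T'_z$, because it misses $T'_{z'}$. By~\eqref{eq:sum}, we get $\sum_{T'_e}\psi/\varphi\le5\eps\delta$. Hence the set $T''=\{x\in T'_e:\psi(x)\le\sqrt\eps\,\varphi(x)\}$ has size $\approx\delta$. Put $\Sigma=\sum_{T''}\varphi$. Lemma~\ref{lem:centroid} and~\eqref{eq:sum} give
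\[(1-\sqrt\eps)^2\,\Sigma\le\sum_{\Omega_e}(\varphi-\psi)^2\le\frac\delta{\alpha(e)}+\frac\delta{|Z|}\,.\]

We claim that the last term is $\ll\Sigma$. By coherence, every vertex remote from $y$ lies in $R(v)\setminus R(y)$ for some neighbour $v$ of $y$. So $q\delta\ge n/2$, and $\delta/|Z|\le2\delta^2/(\eps n)$. On the other hand, $\sum_{T''}1/\varphi\le|\Omega_e|\le K+n/M\le\eps^2n$. The Cauchy--Schwarz inequality now gives $\Sigma\ge|T''|^2/(\eps^2n)$, which proves the claim.

Consequently $\Sigma\le(1+\lo(1))\delta/\alpha(e)$. By~\eqref{eq:phi}, each term of $\Sigma$ is at least $1/\alpha(e)$, and it is at least $2/\alpha(e)$ if $x$ does not decode $e$. So almost all $x\in T'_e$ decode $e$.
\end{proof}

\subsection{Matched edges}
Two edges $e=(y,z)$ and $f=(x,v)$ are \emph{matched} if $x$ decodes $e$, $y$ decodes $f$, and $\beta(x,y)>1$. This relation is symmetric. For the rest of this section, $e=(y,z)$, $f=(x,v)$ and $f'=(x',v')$ are edges chosen independently at random.

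\begin{prop}\label{prop:matched}
The probability that $e$ and $f$ are matched is $\gtrsim u\rho$.
\end{prop}
\begin{proof}
Call $(e,f)$ a \emph{corner} if $x\in T_e$ and $y\in T_f$. We first show that there is $\pi\gtrsim\rho$ such that, given any value of $e$, the probability of a corner is $\approx\pi$.

For $i\in\{j,j^*\}$, let $B_i(y,x)$ be the probability that $x\in T_{(y,z)}$ for a random $z$ with $c(y,z)=i$. Put $B=\frac12(B_j+B_{j^*})$. These matrices lie in $\cA$. By coherence, if $e$ has colour $i$, then the probability of a corner is $\operatorname{tr}(B_iB)/n^2$. The $(y,x)$-entry of $(I-W_i)A_R$ is
\[\Pr[x\in R(y)\setminus R(z)]-\Pr[x\in R(z)\setminus R(y)]\,.\]
By admissibility and~\eqref{eq:rho}, this matrix differs from $B_i$ by the sum of two matrices. The first has entries in $[-1,1]$ and absolute row sums $\ll K$, and the second has entries in $[-2\rho,2\rho]$. Hence
\[\operatorname{tr}(B_iB)=\operatorname{tr}\bigl((I-W_i)A_R(I-S_j)A_R\bigr)+\lo(nK)\,.\]
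Since $A_R(I-S_j)A_R$ is symmetric, we may replace $W_i$ by $S_j$ on the right. The resulting trace does not depend on $i$, and it is at least $\gamma^2|R(y)|(n-|R(y)|)\gtrsim nK$. This gives $\pi$.

Call $e$ \emph{low} if $\alpha(e)>1$ and either $\alpha(\bar e)=1$ or $\alpha(\bar e)\ge\alpha(e)$. If $\alpha(e)>1$, then $e$ or $\bar e$ is low. Let $p_t$ be the probability that $e$ is low and $\alpha(e)\le2^t$. Then $p_0=0$ and, by~\eqref{eq:alpha}, $p_t\le u$ and $p_{\lceil L\rceil}\gtrsim u$.

Consider a corner for which $e$ is low, and suppose that the conclusion of Lemma~\ref{lem:decode} holds for both $(e,x)$ and $(f,y)$. As $e$ is low, $x$ decodes $e$, and so $\beta(x,y)=\alpha(e)>1$. If $e$ and $f$ are not matched, then $1<\alpha(\bar f)<\beta(x,y)/2\le\alpha(f)$. In that case $\bar f$ is low and $\alpha(\bar f)<\alpha(e)/2$. Therefore
\[\pi p_{t+1}\le\pi p_t+\Pr[e\text{ and }f\text{ are matched}]+\lo(u\rho)\,.\]
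Summing over $0\le t<\lceil L\rceil$ completes the proof.
\end{proof}

\begin{prop}\label{prop:growth}
The probability that $e$ is matched with both $f$ and $f'$, while $x$ and $x'$ are remote, is $\ll u\rho^2$.
\end{prop}
\begin{proof}
For a set $Z$ of vertices and an edge $f=(x,v)$, define
\[D_Z(f)=\{w\in V:C_x\cap(C_w+C_Z)\not\le C_v\}\,.\]
This set grows with $Z$, and it contains $x$ if $\alpha(f)>1$. The key observation is that
\begin{equation}\label{eq:growth}
D_Z(e)\subseteq D_{Z\cup\{z\}}(f)\qquad\text{if $e$ and $f$ are matched.}
\end{equation}
Indeed, let $\chi\in C_y\cap(C_w+C_Z)$ with $\chi\notin C_z$. By~\eqref{eq:decode}, we have $\chi=\chi_1+\chi_2$ with $0\ne\chi_1\in C_x\cap C_y$ and $\chi_2\in C_z$. Then $\chi_1\in C_w+C_Z+C_z$. Also $\chi_1\notin C_v$, because $y$ and $v$ are independent.

Let $\Phi_t$ be the expectation of $\one_{\alpha(f)>1}\log|D_Z(f)|$, where $Z$ consists of $t$ further random vertices. Since $0\le\Phi_t\le uL$, some $t<M$ satisfies $\Phi_{t+1}-\Phi_t\le uL/M$. Take $Z$ with this value of $t$. The vertex $z$ is uniform given $Z$ and $f$, so the event
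\[\alpha(f)>1\quad\text{and}\quad|D_{Z\cup\{z\}}(f)|>\tfrac{11}{10}|D_Z(f)|\]
has probability $\ll u$. Given $Z$, $f$ and a vertex $z$ remote from $x$, the probability that $y\in N(x)$ is at most $2\rho$, by~\eqref{eq:rho}. Write $D$ for $D_Z$. By~\eqref{eq:growth} and symmetry, outside an event of probability $\ll u\rho$, if $e$ and $f$ are matched then
\begin{equation}\label{eq:close}
|D(e)\setminus D(f)|\le\tfrac1{10}|D(f)|\qquad\text{and}\qquad|D(f)\setminus D(e)|\le\tfrac1{10}|D(e)|\,.
\end{equation}

Given $Z$, $e$ and $f$, the probability that $x'\in N(y)$ is $\rho$. So, after discarding an event of probability $\ll u\rho^2$, we may assume that~\eqref{eq:close} holds for both $f$ and $f'$. It follows that
\begin{equation}\label{eq:overlap}
\alpha(f)>1\qquad\text{and}\qquad|D(f)\cap D(f')|\ge\tfrac12|D(f)|\,.
\end{equation}
For fixed $Z$ and $w$, stability gives $\Pr[w\in D(f')]\le1/M$. Hence~\eqref{eq:overlap} has probability at most $2u/M$. Finally, given $Z$, $f$ and $f'$ with $x,x'$ remote, the probability that $y\in N(x)\cap N(x')$ is $\mu/n\le2\rho^2$.
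\end{proof}

\section{Vertices as sets of points}\label{sec:points}

We apply Section~\ref{sec:closest} twice, first to $R^-_\sigma$ and then to $R^+_\sigma$.

\begin{lem}\label{lem:dust}
If $\sigma\ll K$ is a threshold, then $|R_\sigma^-(y)|\ll K$.
\end{lem}
\begin{proof}
Otherwise $R=R_\sigma^-$ is admissible on a subsequence. If $e$ is matched with some edge, then $y\in U$. By Proposition~\ref{prop:matched} and the Cauchy--Schwarz inequality, $e$ is matched with both $f$ and $f'$ with probability $\gtrsim u\rho^2$. However, the probability that $y\in U$, $x\in R(y)$ and $x'\in N(x)\cap N(y)$ is at most $u\rho\sigma/n\ll u\rho^2$. This contradicts Proposition~\ref{prop:growth}.
\end{proof}

Let $s$ be the largest size of a clique. Then $s\gtrsim K$. Indeed, if $s\ll K$, then there is a threshold $\sigma$ with $s<\sigma\ll K$, and Lemma~\ref{lem:dust} and~\eqref{eq:union} give $K\ll K$.

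Let $\sigma$ be a threshold with $K\lesssim\sigma\le s$. We index the maximal cliques of size at least $\sigma$ as $Q_p$, for $p\in\cP$, and we call the elements of $\cP$ \emph{points}. We regard a vertex $y$ as the set of points $p$ with $y\in Q_p$. This set has size $\lesssim1$. The group $H$ acts on $\cP$, and we call a vertex \emph{tame} if its points lie in distinct $H$-orbits. If $x$ is tame, then $H_x$ fixes each $p\in x$, and so $C_p\le C_x$.

\begin{lem}\label{lem:tame}
For each point $p$, almost all $x\in Q_p$ satisfy $C_p\le C_x$. The group $H$ moves $\lesssim un/K$ points, and all but $\ll un$ vertices are tame.
\end{lem}
\begin{proof}
Fix $y\in Q_p$. A vertex that contains a point of $p^H$ lies in $N(y^h)$ for some $h\in H$, and hence in $N(y)\cup\Dep(y)$. Therefore $|p^H|\lesssim1+n/(MK)$. So at most $|p^H|\mu\ll K$ vertices of $Q_p$ contain a second point of $p^H$. This proves the first claim. If $p^h\ne p$, then $Q_p\setminus Q_{p^h}\subseteq U$, which proves the second. Summing the bound $|p^H|\mu$ over the moved points proves the third.
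\end{proof}

\begin{prop}\label{prop:points}
Distinct vertices are distinct as sets of points. There are vertices $y,z$ with $|y\setminus z|=1$, and $|Q_p|\approx s$ for every point $p$.
\end{prop}
\begin{proof}
We use the notation of Section~\ref{sec:closest} for the admissible relation $R=R_\sigma^+$. By~\eqref{eq:clique} and~\eqref{eq:union}, all vertices $y,z$ satisfy
\begin{equation}\label{eq:weights}
|R(y)\setminus R(z)|=\sum_{p\in y\setminus z}|Q_p|+\lo(K)\,.
\end{equation}
As $\delta\gtrsim K$, the set $y\setminus z$ is nonempty whenever $y\ne z$.

Call an edge \emph{good} if it is clean and both its ends are tame. All but $\ll unq$ edges are good. Let $e=(y,z)$ be good and let $p\in y\setminus z$. An element $h\in H_z\cap H_p$ fixes $p$ and every point of $y\cap z$. By~\eqref{eq:weights}, we get $|R(y)\setminus R(y^h)|<\delta$, and so $y^h=y$. Thus $C_y\le C_p+C_z$. This has two consequences: every tame $x\in Q_p\cap T'_e$ decodes $e$, and if $\alpha(e)>1$ then $H$ moves $p$. Note also that $|Q_p\setminus T'_e|\le\mu+\eps\delta\ll K$.

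Let $E_p$ be the set of edges $(y,z)$ with $p\in y\setminus z$. By Corollary~\ref{cor:exp}$(a)$, we have $Kq\lesssim|E_p|\le Kq$. If $p$ is moved, then two good edges $e=(y,z)$ and $f=(x,v)$ in $E_p$ are matched as soon as $x\in T'_e$ and $y\in T'_f$. Each edge lies in $\lesssim1$ sets $E_p$. By Lemma~\ref{lem:tame}, the total number of unmatched pairs in the sets $E_p\times E_p$, with $p$ moved, is therefore $\ll unKq^2$.

Suppose that every good edge $e=(y,z)$ with $\alpha(e)>1$ has two distinct points $p,p'$ in $y\setminus z$. By~\eqref{eq:alpha}, there are $\gtrsim unq$ such edges. For each of them, choose $p,p'$ and consider all $f\in E_p$ and $f'\in E_{p'}$. This gives $\gtrsim unK^2q^3=u\rho^2(nq)^3$ triples. In almost all of them, $e$ is matched with both $f$ and $f'$. By~\eqref{eq:clique}, at most $2\mu K$ pairs in $Q_p\times Q_{p'}$ are not remote, so in almost all of them $x$ and $x'$ are remote. This contradicts Proposition~\ref{prop:growth}.

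Hence some edge $(y,z)$ has $|y\setminus z|=1$. By~\eqref{eq:weights} and Lemma~\ref{lem:cliques}$(b)$, almost all $x\in R(y)\setminus R(z)$ satisfy $\lambda(x,y)\approx\delta$. By coherence, the same holds for every pair of this colour. Given any point $p$, strong connectivity provides such a pair $(y',z')$ with $p\in y'\setminus z'$. Almost all $x\in Q_p$ lie in $R(y')\setminus R(z')$ and satisfy $\lambda(x,y')\approx|Q_p|$. So $|Q_p|\approx\delta$ for every $p$, and in particular $s\approx\delta$.
\end{proof}

From now on, fix a threshold $\sigma\in[s/3,s/2]$. Every maximal clique of size less than $\sigma$ has size $\ll K$. Otherwise we could apply Proposition~\ref{prop:points} on a subsequence with a smaller threshold, and reach a contradiction. So $\cQ_\sigma(y)=\cQ_{\sigma'}(y)$ for some threshold $\sigma'\ll K$. By Lemma~\ref{lem:dust} and~\eqref{eq:union},
\begin{equation}\label{eq:cover}
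\text{all but $\ll K$ vertices of $N(y)$ share a point with $y$.}
\end{equation}
With~\eqref{eq:clique}, this gives $\lambda(x,y)=|x\cap y|\,s+\lo(K)$ for all $x,y$. Thus \emph{the colour of $(x,y)$ determines $|x\cap y|$}. In particular, all vertices have the same number $\kappa\lesssim1$ of points, and $|\cP|\approx\kappa n/s\gg1$.

Let $\Lambda$ be the graph in which $y$ and $z$ are adjacent if $|y\setminus z|=1$. It is a nonempty union of colour classes. \emph{From now on, edges (which are still ordered) and neighbours refer to $\Lambda$, and $q$ is the valency of $\Lambda$.} Clearly $q\le\kappa|\cP|$.

\begin{lem}\label{lem:disjoint}
Every colour in $\Lambda$ has valency $\gtrsim|\cP|$. Two vertices are remote if and only if they are disjoint. For each vertex $z$, the vertices disjoint from $z$ induce a connected subgraph of $\Lambda$.
\end{lem}
\begin{proof}
Let $(z,y)$ be an edge of colour $i$. By~\eqref{eq:clique}, some vertex remote from $z$ meets $y$. By coherence, every vertex remote from $z$ meets some $y'$ with $c(z,y')=i$. It then contains the unique point of $y'\setminus z$. Hence $n_i\ge(n-K)/s\gtrsim|\cP|$.

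Remote vertices are disjoint. Let $B$ be the set of vertices of $N(z)$ that are disjoint from $z$, and suppose that $B\ne\emptyset$. A vertex disjoint from $z$ has at most $\kappa^2\ll q$ neighbours that meet $z$. So, by Corollary~\ref{cor:exp}$(a)$, some vertex remote from $z$ has a neighbour in $B$. By coherence, all of them do. Then $|B|\ge(n-K)/q\gtrsim K$, contrary to~\eqref{eq:cover}. The same bound $\kappa^2\ll q$ and Corollary~\ref{cor:exp}$(a)$ show that the subgraph in the last claim has no component of size at most $n/2$.
\end{proof}

\begin{lem}\label{lem:twins}
There are distinct points $p_0,p_1$ with the following property. Almost every $x\in Q_{p_0}$ is tame and admits an element $h\in H$ that maps $p_0$ to $p_1$ and fixes all other points of $x$.
\end{lem}
\begin{proof}
Call a vertex $x$ \emph{free} if it is tame and the sum $\sum_{p\in x}C_p$ is direct. If $C_p\cap C_z\ne0$, then almost all of $Q_p$ lies in $\Dep(z)$, by Lemma~\ref{lem:tame}. So, for a given vertex $z$, there are $\ll|\cP|$ such points $p$, and there are none if $z\notin U$.

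Take a stationary lazy walk $x_0,\ldots,x_t$ on $\Lambda$, with $t$ as in Corollary~\ref{cor:exp}$(b)$. Outside an event of probability $\ll u$, three things hold: all the $x_i$ are tame; each $p\in x_{i+1}\setminus x_i$ satisfies $C_p\cap C_{x_i}=0$; and either $x_t\notin U$ or $x_t\cap x_0=\emptyset$. In this case $x_t$ is free. This is clear if $x_t\notin U$. Otherwise, order the points of $x_t$ by the time at which they last entered the walk. Each $C_p$ then meets the sum of the earlier ones trivially.

Thus all but $\ll un$ vertices are free. There are at least $un$ pairs $(x,p)$ with $p\in x$ and $p$ moved by $H$. So, for some moved point $p_0$, almost all $x\in Q_{p_0}$ are free. For such $x$, the pointwise stabilizer of $x\setminus\{p_0\}$ is transitive on $p_0^H$, by~\eqref{eq:orbit}. Let $p_1$ be any other point of this orbit.
\end{proof}

\section{Proof of Theorem~\ref{thm:stable}}\label{sec:recognition}

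We first determine the vertex-set, and then the colours. We write $y-b+r$ for $(y\setminus\{b\})\cup\{r\}$, and we say that the edge $(y,y-b+r)$ \emph{swaps $b$ for $r$}. Edges and vertices are called disjoint if they involve no common point. For $b\in y$, define the \emph{pencil} and the \emph{link}
\[\Pi(y,b)=\{r\in\cP:y-b+r\in V\}\,,\qquad\lk(b)=\{x\setminus\{b\}:x\in Q_b\}\,.\]
For sets of points, $\Pi\simeq\Pi'$ means that the symmetric difference has size $\ll|\cP|$.

For $r\notin z$, let $w_z(r)$ be the number of neighbours of $z$ that contain $r$. For $b\ne r$, let $X(b,r)=|\lk(b)\cap\lk(r)|$ be the number of edges that swap $b$ for $r$. The number of edges leaving $Q_b$ is
\[\partial(b)=\sum_{r\ne b}X(b,r)=\sum_{z\notin Q_b}w_z(b)=\sum_{y\in Q_b}(|\Pi(y,b)|-1)\,.\]
By Corollary~\ref{cor:exp}$(a)$ and Lemma~\ref{lem:disjoint}, each colour in $\Lambda$ contributes $\gtrsim K|\cP|$ edges to $\partial(b)$.

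\begin{lem}\label{lem:linear}
The following statements hold.
\begin{enumerate}[$(a)$]
\item If an edge disjoint from $z$ swaps $b$ for $r$, then $w_z(b)=w_z(r)$.
\item If two disjoint edges swap $p$ for $a$ and $r$ for $b$, then $X(p,r)+X(a,b)=X(p,b)+X(a,r)$.
\item The colour of an edge that swaps $b$ for $r$ determines $\partial(b)+\partial(r)+2X(b,r)$.
\end{enumerate}
They remain true if $w$, $X$ and $\partial$ count only the edges of colour $i$ or $i^*$, for a fixed colour $i$ in $\Lambda$.
\end{lem}
\begin{proof}
For disjoint $x$ and $z$, the sum $\sum_{r\in x}w_z(r)$ counts the neighbours of $z$ that meet $x$. By Lemma~\ref{lem:disjoint} and coherence, it is constant. This gives $(a)$.

Let $\Delta\in\cA$ be the Laplacian of the graph whose edges are counted, and let $J\in\cA$ be the matrix with entries $|x\cap y|$. Then $J\one_y=\sum_{p\in y}\one_{Q_p}$. Moreover, $\one_{Q_p}^{\mathsf T}\Delta\one_{Q_r}$ equals $\partial(p)$ if $p=r$, and $-X(p,r)$ otherwise. Since $J\Delta J\in\cA$, the sum $\sum_{p\in y,\,r\in x}X(p,r)$ is constant on disjoint pairs $(x,y)$. This gives $(b)$. For an edge $(y,y')$, evaluating the quadratic form of $J\Delta J$ at $\one_y-\one_{y'}$ gives $(c)$.
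\end{proof}

\subsection{The vertex-set}

\begin{lem}\label{lem:Theta}
There are a set $\Theta$ of $\ell\gtrsim|\cP|$ points and a positive integer $k\approx\kappa\ell/|\cP|$ such that:
\begin{enumerate}[$(a)$]
\item the links of any two points of $\Theta$ differ in $\ll K$ elements;
\item for each $a\in\Theta$, almost all $y\in Q_a$ satisfy $\Pi(y,a)\simeq\Theta$;
\item almost all vertices $y$ satisfy $|y\cap\Theta|=k$.
\end{enumerate}
\end{lem}
\begin{proof}
All links have size $\approx s$. By Lemma~\ref{lem:twins}, there is $\eta$, with $(\kappa+1)\mu\le\eta\ll K$, such that $\lk(p_0)$ and $\lk(p_1)$ differ in at most $\eta$ elements. Let $\Theta_0$ be the set of points $a\ne p_0,p_1$ with $X(p_0,a)>2\eta$. The other points contribute $\ll K|\cP|$ to $\partial(p_0)$, so $|\Theta_0|\gtrsim|\cP|$.

Let $a,b\in\Theta_0$ be distinct. At most $\mu$ vertices contain two given points. So we can choose an edge that swaps $p_0$ for $a$ and avoids $p_1$ and $b$, and then a disjoint edge that swaps $p_1$ for $b$. By Lemma~\ref{lem:linear}$(b)$,
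\[X(a,b)=X(p_0,a)+X(p_0,b)-|\lk(p_0)|+\lo(K)\,.\]
Put $B_a=\lk(p_0)\setminus\lk(a)$. Counting only inside $\lk(p_0)$ gives
\[X(a,b)\ge X(p_0,a)+X(p_0,b)-|\lk(p_0)|+|B_a\cap B_b|\,.\]
Hence $|B_a\cap B_b|\ll K$. By the Cauchy--Schwarz inequality,
\[\Bigl(\sum_{a\in\Theta_0}|B_a|\Bigr)^2\le s\sum_{a,b\in\Theta_0}|B_a\cap B_b|\ll K^2|\Theta_0|^2\,.\]
So there is a set $\Theta$, consisting of almost all of $\Theta_0$, on which $|B_a|\ll K$. This proves $(a)$. It also shows that almost all $I\in\lk(p_0)$ satisfy $\{r:I\cup\{r\}\in V\}\simeq\Theta$, which proves $(b)$.

By $(b)$, the function $|y\cap\Theta|$ changes along a negligible proportion of the edges. It takes $\lesssim1$ values. By Corollary~\ref{cor:exp}$(a)$, one value $k$ is taken at almost all vertices. The mean of the function is $\approx\ell s/n\approx\kappa\ell/|\cP|\gtrsim1$, and the lemma follows.
\end{proof}

For an edge $e=(y,y')$ that swaps $b$ for $r$, put
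\[\ell(e)=|\Pi(y,b)|\,,\qquad w(e)=w_y(r)\,,\qquad\tau(e)=\sum_{a\in y\cap y'}|\Pi(y,a)\setminus\Pi(y',a)|\,.\]

\begin{lem}\label{lem:edges}
Every pencil has size $\approx\ell$, and every edge $e$ satisfies $\tau(e)=2\ell\,(w(e)-k)+\lo(\ell)$. In particular, $w(e)\ge k$.
\end{lem}
\begin{proof}
The common neighbours of $y$ and $y'$ form two complete subgraphs with no edges between them: $\ell(e)-2$ of them contain $y\cap y'$, and $w(e)-1$ of them are contained in $y\cup y'$. So the colour of $e$ determines $\ell(e)+w(e)$, and hence it determines $\ell(e)$ up to $\kappa$.

Let $\Xi$ be the number of walks $y,x,x',y'$ in $\Lambda$ with $|x\cap y'|=|x'\cap y|=\kappa-2$. These walks are given by $x=y-a+p$ and $x'=y'-a+p$, where $a\in y\cap y'$ and $p\notin y\cup y'$. Hence
\[\Xi=q-\ell(e)-\tau(e)+O(\kappa^2)\,.\]
We also compute $\Xi$ by inclusion--exclusion. By coherence, the colour of $e$ determines the number of all walks $y,x,x',y'$, the number with $|x\cap y'|\ge\kappa-1$, and the number with $|x'\cap y|\ge\kappa-1$. With $g=\ell(e)+w(e)-3$, the number that satisfy both inequalities is
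\[1+g+g^2-2(\ell(e)-2)(w(e)-1)\,.\]
It follows that the colour of $e$ determines $\tau(e)-2\ell(e)w(e)$ up to $O(\kappa^2)$.

Now consider the edges with $b\in\Theta$. Each colour in $\Lambda$ accounts for a proportion $\gtrsim1$ of them, and they form a proportion $\gtrsim1$ of all edges. By Lemma~\ref{lem:Theta}$(b)$ and $(c)$, almost all of them satisfy $r\in\Theta$, $\ell(e)\approx\ell$ and $w(e)=k$. For given $b,r\in\Theta$, Lemma~\ref{lem:Theta}$(a)$ shows that only $\ll K$ vertices $x\in Q_b$ have $x-b+r\notin V$. So the sum of $\tau(e)$ over the edges that swap $b$ for $r$ is $\ll Kq$. Thus almost all the edges under consideration also satisfy $\tau(e)\ll\ell$.

Every colour in $\Lambda$ therefore contains an edge with all four properties. Hence every edge satisfies $\ell(e)\approx\ell$ and the stated formula for $\tau(e)$.

It remains to exclude pencils of size $1$. We have $\partial(b)\le(1+\lo(1))s\ell$ for every point, and $\partial(b)\approx s\ell$ for $b\in\Theta$. By Lemma~\ref{lem:linear}$(c)$, every edge satisfies $\partial(b)+\partial(r)\approx2s\ell$. So $\partial(b)\approx s\ell$ for every point. Then $nq=\sum_b\partial(b)\approx n\kappa\ell$, and all $\kappa$ pencils at each vertex must have size $\approx\ell$.
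\end{proof}

\begin{lem}\label{lem:w}
We have $w_z(r)=k$ whenever $r\notin z$. For every edge $(y,y')$ and every $a\in y\cap y'$, we have $\Pi(y,a)\simeq\Pi(y',a)$.
\end{lem}
\begin{proof}
Call $z$ \emph{regular} if $w_z$ is identically $k$. By Lemmas~\ref{lem:disjoint} and~\ref{lem:linear}$(a)$, the multiset $\{w_z(r):r\in x\}$ is the same for all $x$ disjoint from $z$. Every $r\notin z$ lies in such an $x$, by~\eqref{eq:clique}. So each value of $w_z$ is taken on at least $(n-K)/s\gtrsim|\cP|$ points. Consequently, $z$ is regular as soon as $w_z(r)=k$ for almost all $r$.

Consider the graph on $\cP$ that joins two points if some edge swaps them. Moving along a path of $\Lambda$ carries the points of one vertex to the points of another by swaps. So every vertex meets every component of this graph. By Corollary~\ref{cor:exp}$(b)$, each component is covered by at most $\kappa$ balls of radius $\lesssim1$, and hence it has diameter $\lesssim1$. By Lemma~\ref{lem:linear}$(a)$, any two points $r,r'$ in one component satisfy $w_z(r)=w_z(r')$ for almost all $z$.

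We may thus choose $z$ such that, on each component, $w_z$ takes a single value at almost all points. This value is nonzero, because the component contains a pencil of $z$. By Lemma~\ref{lem:edges}, it is at least $k$. Since $\sum_rw_z(r)=q\approx\kappa\ell\approx k|\cP|$, the vertex $z$ is regular.

Let $y$ be regular, and let $e=(y,y')$ be an edge. By Lemma~\ref{lem:edges}, we have $\tau(e)\ll\ell$, and so $\Pi(y,a)\simeq\Pi(y',a)$ for all $a\in y\cap y'$. The remaining pencils of $y$ and $y'$ coincide. Hence $w_{y'}$ and $w_y$ agree at almost all points, and $y'$ is regular. As $\Lambda$ is connected, the lemma follows.
\end{proof}

\begin{prop}\label{prop:product}
There is a partition of $\cP$ into $d=\kappa/k$ parts $P_1,\ldots,P_d$ of equal size $m$, such that $V$ consists of all sets that meet each part in $k$ points.
\end{prop}
\begin{proof}
Suppose that two pencils $\Pi(z,b)$ and $\Pi(z,b')$ share a point $r\notin z$. The vertices $z-b+r$ and $z-b'+r$ are adjacent, so Lemma~\ref{lem:w} gives
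\[\Pi(z,b)=\Pi(z-b+r,r)\simeq\Pi(z-b'+r,r)=\Pi(z,b')\,.\]
Conversely, pencils at $z$ that are pairwise $\simeq$ have a common point outside $z$. Each point outside $z$ lies in exactly $k$ pencils. Hence the pencils at $z$ fall into $d$ groups of $k$. Outside $z$, pencils in one group coincide and pencils in different groups are disjoint.

Let $\Theta_1,\ldots,\Theta_d$ be the disjoint sets obtained in this way at one fixed vertex. Say that $b\in z$ has \emph{type $t$ in $z$} if $\Pi(z,b)\simeq\Theta_t$. Along an edge, the points that stay keep their types, and the new point inherits the type of the old one. Since $\Lambda$ has diameter $\lesssim1$, each vertex has $k$ points of each type.

We claim that the type of a point does not depend on the vertex. Let $b$ have type $t$ in $z$. Replace the points of $z$ other than $b$, one at a time, by random points of the sets $\Theta_1,\ldots,\Theta_d$ that correspond to their types. Each step fails to be an edge with negligible probability, and the same holds if we finally replace $b$ too. So almost all sets $x$ with $k$ points in each of $\Theta_1,\ldots,\Theta_d$ have two properties: $x\in V$, and $x-a+b\in V$ for all $a\in x\cap\Theta_t$. If $b$ had two different types, some vertex $x$ would satisfy $w_x(b)\ge2k$, contrary to Lemma~\ref{lem:w}.

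Let $P_t$ be the set of points of type $t$. Every vertex meets each $P_t$ in $k$ points. Since $w_z(r)=k$ for all $r\notin z$, every swap within a part takes vertices to vertices. So $V$ is as claimed. Finally, the ends of an edge that swaps two points of $P_t$ have $|P_t|-2$ common neighbours. A colour class in $\Lambda$ is connected, so it contains such edges for every $t$. Hence all parts have the same size.
\end{proof}

Note that $m=|\cP|/d\gg\kappa$ and $q\lesssim m$.

\subsection{The colours}

\begin{lem}\label{lem:upper}
The colour of a pair determines its profile up to order.
\end{lem}
\begin{proof}
Let $\pi(x,y)$ be the partition of the integer $|x\setminus y|$ with parts $|(x\setminus y)\cap P_t|$. We show by induction on $|x\setminus y|$ that $c(x,y)$ determines $\pi(x,y)$. This is clear for $|x\setminus y|\le1$.

Consider the neighbours $y'$ of $y$ with $|x\setminus y'|=|x\setminus y|-1$. If $|x\setminus y|=2$, then there are four of them when $\pi(x,y)=(2)$, and two when $\pi(x,y)=(1,1)$. Suppose that $|x\setminus y|\ge3$. By induction and coherence, $c(x,y)$ determines the set of partitions $\pi(x,y')$. These are obtained by removing one box from the Young diagram of $\pi(x,y)$. If there are at least two, then $\pi(x,y)$ is their union. If there is only one, then $\pi(x,y)$ is the unique rectangle obtained from it by adding a box.
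\end{proof}

\begin{lem}\label{lem:lower}
The profile of a pair determines its colour.
\end{lem}
\begin{proof}
\emph{Step 1: each colour in $\Lambda$ is realized by $H$.} Fix a colour $j$ in $\Lambda$, and let $X$ and $\partial$ count only the edges of colour $j$ or $j^*$. The points $p_0,p_1$ of Lemma~\ref{lem:twins} lie in the same part $P_t$. By Lemma~\ref{lem:linear}$(a)$, we have $\partial(a)=\partial(p_0)+O(\kappa K)$ for all $a\in P_t$. By Lemma~\ref{lem:linear}$(b)$,
\[X(p_0,p_1)=X(p_0,b)+X(a,p_1)-X(a,b)\]
for all distinct $a,b\in P_t\setminus\{p_0,p_1\}$. Averaging over $a$ and $b$ gives $(m-2)X(p_0,p_1)=\partial(p_0)+O(\kappa K)$. So $X(p_0,p_1)\gtrsim K$.

By Lemma~\ref{lem:twins}, after interchanging $p_0$ and $p_1$ if necessary, there is an edge $(x,x')$ of colour $j$ such that $x$ is tame, $x'=x-p_0+p_1$, and some $h\in H$ maps $p_0$ to $p_1$ and fixes the other points of $x$.

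\emph{Step 2: most swaps preserve colours.} We claim that, for every colour $i$,
\begin{equation}\label{eq:pure}
\bigl|\{y:c(x,y)=i,\ |y\cap x|=|y\cap x'|,\ c(x',y)\ne i\}\bigr|\ll n_i\,.
\end{equation}
Choose a random $y$ with $c(x,y)=i$, and then a random vertex $z$ that contains $y\setminus x$ and is disjoint from $x$. These are conditions on colours. By coherence, $z$ is uniform among the vertices remote from $x$. So, apart from an event of negligible probability, $z$ is tame and independent of $x$.

In that case $H=H_xH_z$, and we may change $h$ by an element of $H_x$ so that it also fixes every point of $z$. Then $p_1\notin x\cup z$, and so $p_1\notin y$. If $|y\cap x|=|y\cap x'|$, then also $p_0\notin y$. Hence $y^h=y$ and $c(x',y)=i$. This proves~\eqref{eq:pure}.

By coherence, and since $j$ was arbitrary, \eqref{eq:pure} holds for every edge $(x,x')$. Count the triples $(x,x',y)$ in the other order and use coherence again. We find that, for \emph{every} pair $(x,y)$, only $\ll m$ neighbours $x'$ of $x$ satisfy $|y\cap x'|=|y\cap x|$ and $c(x',y)\ne c(x,y)$.

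\emph{Step 3: the colour depends only on the intersection.} Take any pair $(x,y)$. Replace the points of $x\setminus y$ and of $y\setminus x$, one at a time, by random unused points of the same parts. By Step~2, the colour changes with negligible probability. So $c(x,y)$ is the colour of almost all pairs with intersection $x\cap y$. We may therefore write $c(x,y)=\bar c(x\cap y)$.

\emph{Step 4: complements.} We argue as in~\cite[Section~2]{Eberhard}. Let a vertex $y$ be the disjoint union of two sets $I$ and $I'$, and choose $x$ with $x\cap y=I$. There are vertices $z$ with $z\cap x=\emptyset$ and $|z\cap y|=|I'|$, and all of them satisfy $z\cap y=I'$. By coherence, $\bar c(I)$ determines $\bar c(I')$.

Now let $I'$ and $I''$ be subsets of vertices with $|I'\cap P_t|=|I''\cap P_t|$ for every $t$. As $m\ge3k$, there is a set $I$, disjoint from both, such that $I\cup I'$ and $I\cup I''$ are vertices. Hence $\bar c(I')=\bar c(I'')$.
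\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
By Proposition~\ref{prop:product} and Lemmas~\ref{lem:upper} and~\ref{lem:lower}, the configuration $\X$ is a Cameron sandwich when $\nu$ is large. This contradicts the choice of the sequence.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We need the following result, which depends on the classification of finite simple groups.

\begin{thm}[Pyber~\cite{Pyber}]\label{thm:pyber}
There is an absolute constant $a>0$ such that every finite group $G$ has an abelian subgroup of order at least $2^{a\sqrt{\log|G|}}$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\X$ be a primitive coherent configuration that is not a Cameron sandwich, so that $n\ge3$. Put $L=\log n$ and $M=\lceil L^{C_0}\rceil$. By Theorem~\ref{thm:stable}, no subgroup of $\Aut(\X)$ is $M$-stable.

Let $H\le\Aut(\X)$ be abelian. If $H\ne1$, then there is a set $Z$ of at most $M$ vertices such that more than $n/M$ vertices have a smaller orbit under $H_{(Z)}$ than under $H$. By~\eqref{eq:orbit}, each of these orbits shrinks by a factor of at least $2$. So replacing $H$ by $H_{(Z)}$ lowers $\E_x\log|x^H|$ by more than $1/M$. This quantity lies in $[0,L]$, and hence we reach the trivial group after at most $ML$ replacements. Therefore $H$ has a base of size at most $M^2L$, and $\log|H|\le M^2L^2$. Theorem~\ref{thm:pyber} now gives
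\[\log|\Aut(\X)|\le a^{-2}M^4L^4\,.\]

A nontrivial automorphism that moved at most $n/M$ vertices would generate an $M$-stable group. Hence $\RelFix(\X)\le1-1/M$. Since $L\ge\log3>1$, both bounds have the required form for a suitable constant $C$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Part $(a)$ follows from Theorem~\ref{thm:main} and Remark~\ref{rem:sandwich}. Eberhard~\cite[Section~1]{Eberhard} showed that the sandwich conjecture implies the bound in $(b)$. He also constructed infinitely many nonschurian primitive coherent configurations with at least $\exp(n^{1/8})$ automorphisms.

For $(c)$, let $\X'$ be the coherent closure of $\Gamma$, that is, the coarsest coherent configuration in which $\Gamma$ is a union of colour classes. Then $\Aut(\X')=\Aut(\Gamma)$. The colour classes of $\X'$ are unions of colour classes of $\X$, so $\X'$ is primitive. Apply Theorem~\ref{thm:main} and Remark~\ref{rem:sandwich} to $\X'$.
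\end{proof}

The constant $C$ cannot be smaller than $2$, as the configurations formed by the lines of the projective spaces over $\mathbb{F}_2$ show. We do not know whether $|\Aut(\X)|\le n^{O(\log n)}$ holds for every primitive coherent configuration that is not a Cameron sandwich.

\begin{thebibliography}{99}

\bibitem{Babai81} L.~Babai. On the order of uniprimitive permutation groups. \emph{Annals of Mathematics}, 113:553--568, 1981.

\bibitem{Babai14} L.~Babai. On the automorphism groups of strongly regular graphs I. In \emph{Proceedings of ITCS '14}, pages 359--368, 2014.

\bibitem{BabaiICM} L.~Babai. Groups, graphs, algorithms: the graph isomorphism problem. In \emph{Proceedings of the International Congress of Mathematicians}, Rio de Janeiro, 2018.

\bibitem{BS} L.~Babai and M.~Szegedy. Local expansion of symmetrical graphs. \emph{Combinatorics, Probability and Computing}, 1:1--11, 1992.

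\bibitem{BRS} B.~Barak, P.~Raghavendra, and D.~Steurer. Rounding semidefinite programming hierarchies via global correlation. In \emph{Proceedings of FOCS 2011}, pages 472--481, 2011.

\bibitem{BP} M.~Barbieri and P.~Poto\v{c}nik. Vertex-primitive digraphs with large fixity. arXiv preprint, 2023.

\bibitem{BDKY} I.~Benjamini, H.~Duminil-Copin, G.~Kozma, and A.~Yadin. Disorder, entropy and harmonic functions. \texttt{arXiv:1111.4853}.

\bibitem{BG} T.~C. Burness and R.~M. Guralnick. Fixed point ratios for finite primitive groups and applications. \emph{Advances in Mathematics}, 411:108778, 2022.

\bibitem{Cameron} P.~J. Cameron. Finite permutation groups and finite simple groups. \emph{Bulletin of the London Mathematical Society}, 13:1--22, 1981.

\bibitem{CST} X.~Chen, X.~Sun, and S.-H. Teng. A bound on the number of automorphisms of strongly regular graphs, as reported in~\cite[Section~1]{SW}.

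\bibitem{Eberhard} S.~Eberhard. Hamming sandwiches. \emph{Combinatorica}, 43, 2023. \texttt{arXiv:2203.03687}.

\bibitem{GKST} O.~Goldreich, H.~Karloff, L.~J. Schulman, and L.~Trevisan. Lower bounds for linear locally decodable codes and private information retrieval. \emph{Computational Complexity}, 15:263--296, 2006.

\bibitem{Kivva} B.~Kivva. A characterization of Johnson and Hamming graphs and proof of Babai's conjecture. \texttt{arXiv:1912.11427}.

\bibitem{Kivva4} B.~Kivva. On the automorphism groups of rank-4 primitive coherent configurations. \texttt{arXiv:2110.13861}.

\bibitem{LS} M.~W. Liebeck and J.~Saxl. Minimal degrees of primitive permutation groups, with an application to monodromy groups of covers of Riemann surfaces. \emph{Proceedings of the London Mathematical Society}, 63:266--314, 1991.

\bibitem{Metsch} K.~Metsch. Improvement of Bruck's completion theorem. \emph{Designs, Codes and Cryptography}, 1:99--116, 1991.

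\bibitem{Pyber} L.~Pyber. How abelian is a finite group? In \emph{The Mathematics of Paul Erd\H{o}s I}, volume 13 of \emph{Algorithms and Combinatorics}, pages 372--384. Springer, 1997.

\bibitem{PS} L.~Pyber and S.~V. Skresanov. On the automorphism group of a distance-regular graph. \texttt{arXiv:2312.00383}.

\bibitem{SW} X.~Sun and J.~Wilmes. Structure and automorphisms of primitive coherent configurations. \texttt{arXiv:1510.02195}.

\end{thebibliography}
\end{document}
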